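\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{corollary}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\sfP}{\mathsf{P}}
\newcommand{\sfM}{\mathsf{M}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
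\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\io}[1]{{}^{\iota}#1}

\title[The global Langlands correspondence in families]{The global Langlands correspondence in families for $\GL_n$ over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $U$ be a smooth affine curve over a finite field $\mathbb F_q$ of characteristic $p$, and let $n\geq 1$. By the work of Drinfeld and L.~Lafforgue, irreducible $\ell$-adic representations of $\pi_1(U)$ correspond to cusp forms for $\GL_n$. After adjoining $\sqrt q$, we extend this correspondence to all finite coefficient rings of order prime to $p$: the $n$-dimensional pseudorepresentations of $\pi_1(U)$ over such a ring are exactly the systems of Hecke eigenvalues of automorphic functions. We deduce that every pseudodeformation ring of $\pi_1(U)$ at a prime $\ell\neq p$ is isomorphic to a completed Hecke algebra, and so is reduced and $\ell$-torsion free. There is no further hypothesis on $\ell$, and the residual representation may be reducible with arbitrary multiplicities. The proof is a global converse theorem in families.
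\end{abstract}

\maketitle

\section{Introduction}

The Langlands correspondence for $\GL_n$ over a global function field, due to Drinfeld for $n=2$ and to L.~Lafforgue in general (\cite{Laf}), matches cuspidal automorphic representations with irreducible $\ell$-adic Galois representations. Each side has an integral structure. Congruences between automorphic forms are recorded by a Hecke algebra, and infinitesimal deformations of Galois representations by a deformation ring. The correspondence compares the characteristic zero points of these two rings, and one expects the rings themselves to agree. This is the function field form of the ``big $R=\TT$'' conjecture (see \cite{Eme} for number fields and \cite{Zhu} for a categorical framework). It asks for more than a bijection, because a deformation ring could have torsion or nilpotents that no $\ell$-adic representation detects. We prove it here for all affine curves.

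Let $X$ be a smooth projective geometrically connected curve over $\mathbb F_q$, of characteristic $p$, with function field $F$ and ring of ad\`eles $\A$. Let $S$ be a nonempty finite set of places and let $U=X\smallsetminus S$. Write $G_n=\GL_n$, and let $\ZZ'$ be the integral closure of $\ZZ[1/p]$ in $\mathbb Q(\sqrt q)\subset\C$. For a place $w\in U$, let $\HH_w$ be the spherical Hecke algebra of $G_n(F_w)$ over $\ZZ'$, and let $x_w\in G_n(\HH_w)$ be the companion matrix of the universal Satake parameter. Thus $\HH_w$ is the polynomial ring on the coefficients of the characteristic polynomial of $x_w$, with $\det x_w$ inverted. For a compact open subgroup $K_S$ of $G_n(F_S)$, the ring $\HH=\bigotimes_{w\in U}\HH_w$ acts on functions on
$$Y(K_S)=G_n(F)\backslash G_n(\A)/K_SK^S,\qquad K^S=\prod_{w\in U}G_n(\OO_w).$$
Let $\TT(K_S)$ be its image in the endomorphisms of the space of all complex functions on $Y(K_S)$.

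On the Galois side we use pseudorepresentations in the form of Chenevier's determinants (\cite{Che}). An $n$-dimensional determinant of a group $\Gamma$ over a commutative ring $A$ is a multiplicative polynomial law $D:A[\Gamma]\to A$, homogeneous of degree $n$. Every representation $\Gamma\to G_n(A)$ has one. When $A$ is finite, a determinant of $\pi_1(U)$ is continuous if it factors through a finite continuous quotient. If $A$ is also a $\ZZ'$-algebra, such a $D$ defines a homomorphism
$$\theta_D:\HH\to A,$$
which sends the characteristic polynomial of $x_w$ to that of a geometric Frobenius element $\Fr_w$.

\subsection{The correspondence over finite rings}

Our main result describes the homomorphisms that arise in this way. Write $I_v^\alpha$ for the ramification groups at $v$ in the upper numbering.

\begin{thm}\label{thm:main}
Let $A$ be a commutative $\ZZ'$-algebra of finite cardinality and let $\theta:\HH\to A$ be a $\ZZ'$-algebra homomorphism. The following are equivalent.
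\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\theta=\theta_D$ for a continuous $n$-dimensional determinant $D$ of $\pi_1(U)$ over $A$.
\item For some $K_S$, there is a function $Y(K_S)\to A$ on which $\HH$ acts through $\theta$ and whose values generate the unit ideal of $A$.
\item For some $K_S$, the homomorphism $\theta$ factors through $\TT(K_S)$.
\end{enumerate}
The determinant $D$ is unique. If it factors through a finite quotient in which $I_v^\alpha$ is trivial for all $v\in S$, then $K_S$ can be chosen to depend only on $X$, $S$, $n$ and $\alpha$.
\end{thm}

The implications (b)$\Rightarrow$(c)$\Rightarrow$(a) follow from Lafforgue's theorem by standard arguments. Our contribution is (a)$\Rightarrow$(b). In particular, every continuous representation $\pi_1(U)\to G_n(A)$ is automorphic, whether or not it lifts to characteristic zero.

\subsection{Pseudodeformation rings as Hecke algebras}

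Let $\ell\neq p$, and let $\OO$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with a $\ZZ'$-algebra structure and with residue field $k$. Let $\bar D$ be a continuous $n$-dimensional determinant of $\pi_1(U)$ over $k$, and let $R_{\bar D}$ be its universal deformation ring over $\OO$.

\begin{thm}\label{thm:RT}
For every sufficiently small $K_S$, the homomorphism $\theta_{\bar D}$ defines a maximal ideal $\mm$ of $\TT(K_S)\otimes_{\ZZ'}\OO$, and there is an isomorphism of $\HH\otimes_{\ZZ'}\OO$-algebras
$$R_{\bar D}\simeq \big(\TT(K_S)\otimes_{\ZZ'}\OO\big)^\wedge_\mm .$$
In particular $R_{\bar D}$ is reduced and flat over $\OO$.
\end{thm}

The rings $\TT(K_S)$ do not involve $\ell$, so they give a common integral model for the pseudodeformation rings at all primes $\ell\neq p$.

Earlier integral results of this kind concern irreducible $\bar D$. The Taylor--Wiles method gives $R=\TT$ theorems over function fields under hypotheses on the residual image (\cite{BK,BHKT}). De Jong showed in \cite{dJ} that his conjecture on representations over $k((t))$ makes the fixed-determinant deformation ring of a geometrically irreducible representation finite and flat, at least when $\ell\nmid n$. Together with Lafforgue's theorem, this essentially gives Theorem~\ref{thm:RT} for such representations. De Jong proved the conjecture for $n=2$, and Gaitsgory treated $\ell\neq2$ by constructing Hecke eigensheaves over $k((t))$ (\cite{Gai}). Our proof uses neither the conjecture nor the geometric Langlands correspondence.

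For reducible residual representations, Fakhruddin, Khare and Patrikis construct automorphic lifts in many cases, allowing extra ramification (\cite{FKP}). With $\Ql$-coefficients, Gaitsgory, Lin and Reeves have recently used weights to describe the structure of the excursion algebra (\cite{GLR}). Neither method controls torsion in $R_{\bar D}$. To our knowledge, Theorem~\ref{thm:RT} is the first general result for reducible $\bar D$, where the cuspidal and Eisenstein components of $\operatorname{Spec}R_{\bar D}$ have different dimensions and meet in the special fiber.

\subsection{Gamma factors and a converse theorem in families}

The method comes from the local theory. In \cite{MT}, Moss and Trias turn the type II theta correspondence into a homomorphism of Bernstein centers over any $\ZZ[1/p]$-algebra. They prove each identity over a reduced torsion-free ring, where a dense set of complex points suffices, and only afterwards extend scalars. They then identify rings by computing gamma factors against a whole family of twists, following Helm and Moss (\cite{HM}). We apply this idea to the global $\GL_n\times \GL_{n-1}$ converse theorem of Piatetski-Shapiro (\cite{CPS}), which is how Deligne's induction principle produces cusp forms in \cite{Lau,Laf}. Over a finite ring there are three obstacles.

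First, there is no spectral decomposition, so twisting by individual eigenforms loses information. We twist instead by a Hecke module of forms on $G_{n-1}$ that are supercuspidal of a fixed type at $S$. Its Hecke algebra is finite over $\OO$ and carries a true Galois representation. Restricting the twists in this way costs only some level at $S$.

Second, a determinant does not come with a sheaf, so its $L$-functions have no obvious functional equation. We write the functional equation as an identity in $K_1$ of a group ring. By a vanishing theorem for $SK_1$ (\cite{IV,CPT}), this identity can be checked in characteristic zero. For sheaves with torsion or noncommutative coefficients, related formulas are due to Yasuda and Witte (\cite{Yas,Wit}).

Third, inertia invariants do not commute with base change. So there are no Euler factors at the places where the twists ramify, and the usual requirement that the complete $L$-function be entire has no meaning. Proposition~\ref{prop:euler} replaces it. It lifts the partial $L$-function to a torsion-free ring in such a way that every complex specialization is divisible by the missing Euler factors.

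\subsection{Further directions}

We make no claim about the everywhere unramified case $S=\emptyset$. Theorem~\ref{thm:main} applies to a determinant of $\pi_1(X)$ after removing any one place, but we do not lower the level at that place. It would also be interesting to describe the representation of $G_n(F_S)$ generated by our eigenfunctions in terms of the local Langlands correspondence in families.

\section{Hecke algebras and cuspidal support}\label{sec:hecke}

In this section we fix conventions and prove (b)$\Rightarrow$(c)$\Rightarrow$(a).

\subsection{Conventions}

Let $d_w$ be the degree of a place $w$ and let $q_w=q^{d_w}$. Define the degree of an id\`ele by $|x|=q^{-\deg x}$, and put $\deg h=\deg\det h$ for a matrix $h$. We fix a decomposition group and a geometric Frobenius element $\Fr_w$ at each place. Uniformizers correspond to geometric Frobenius elements under class field theory.

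A finite ring is a product of local rings, so we may assume that $A$ is a local $\OO$-algebra, with $\OO$ as in the introduction. Fix an isomorphism of $\ZZ'$-algebras $\Ql\simeq\C$. From now on $\HH_w$, $\HH$ and $\TT=\TT(K_S)$ denote the extensions of scalars to $\OO$, and unadorned tensor products are over $\OO$. A determinant is determined by the characteristic polynomials of group elements (\cite[Lem.~1.12]{Che}), so the uniqueness of $D$ follows from the Chebotarev density theorem.

We use Lafforgue's theorem in the following form (\cite[Th.~VI.9, Cor.~VII.5]{Laf}). Let $\tau$ be a cuspidal automorphic representation of $G_r(\A)$ whose central character has finite order. Then there is a continuous irreducible $r$-dimensional $\Ql$-representation $\sigma_\tau$ of the Galois group of $F$ that matches $\tau$ at every place under the local Langlands correspondence. In particular $\det\sigma_\tau$ is the central character $\omega_\tau$, and the local $L$- and $\varepsilon$-factors of $\tau$ and $\sigma_\tau$ agree, also after twisting by a character.

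\subsection{The structure of $\TT$}

Consider tuples $\pi=(\pi_1,\dots,\pi_r)$ of cuspidal representations of groups $G_{n_i}(\A)$, with $\sum n_i=n$ and with central characters of finite order, such that the parabolic induction of $\pi$ to $G_n(\A)$ has a nonzero $K_SK^S$-fixed vector. Twisting each $\pi_i$ by $z_i^{\deg}$ does not affect the existence of such a vector. The Satake parameters of these twists define a homomorphism
$$\theta_\pi:\HH\otimes\C\to\C[z_1^{\pm1},\dots,z_r^{\pm1}].$$
By Harder's finiteness theorem (\cite{Har}) there are finitely many such tuples up to twist. Let $\Pi$ be a set of representatives.

\begin{lemma}\label{lem:embedding}
The $\theta_\pi$ induce an embedding $\TT\otimes\C\hookrightarrow\prod_{\pi\in\Pi}\C[z_1^{\pm1},\dots,z_r^{\pm1}]$.
\end{lemma}

\begin{proof}
The action of $\HH$ on functions is given by matrices defined over $\ZZ'$, so $\TT\otimes\C$ is the image of $\HH\otimes \C$ in the endomorphisms of complex functions. For $z$ in a nonempty open set, Eisenstein series give nonzero functions on $Y(K_S)$ whose eigenvalues are those of $\theta_\pi$ at $z$. Hence $\theta_\pi$ factors through $\TT\otimes\C$.

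Conversely, an operator in the kernel of every $\theta_\pi$ kills all pseudo-Eisenstein series of level $K_SK^S$ attached to cuspidal data. For each unitary central character, these span a dense subspace of the $L^2$-space (\cite[II.1.12]{MW}). So the operator kills these $L^2$-spaces, and therefore every finitely supported function. Its matrix is then zero.
\end{proof}

Choose the ring of integers $\OO'$ of a finite extension over which all the $\sigma_{\pi_i}$ are defined. Since $\TT$ is torsion free, the lemma gives an embedding
\begin{equation}\label{eq:B}
\TT\hookrightarrow\BB=\prod_{\pi\in\Pi}\OO'[z_1^{\pm1},\dots,z_r^{\pm1}].
\end{equation}
Fix $w\in U$. On the factor indexed by $\pi$, the eigenvalues of $x_w$ are the $z_i^{d_w}$ multiplied by $\ell$-adic units. So the $z_i^{\pm1}$ are integral over $\HH_w$, and both $\BB$ and $\TT$ are finite over $\HH_w$. In particular $\TT$ is a reduced flat $\OO$-algebra of finite type.

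\begin{prop}\label{prop:easy}
In Theorem~\ref{thm:main}, \textup{(b)} implies \textup{(c)}, and \textup{(c)} implies \textup{(a)}.
\end{prop}

\begin{proof}
An operator that vanishes in $\TT$ has zero matrix, so it kills all $A$-valued functions. This gives (b)$\Rightarrow$(c).

Assume (c), and let $\mm\subset\TT$ be the preimage of the maximal ideal of $A$. Then $\TT^\wedge_\mm$ is a closed subring of the profinite ring $\BB^\wedge_\mm=\BB\otimes_\TT\TT^\wedge_\mm$. The representations $\bigoplus_i\sigma_{\pi_i}\otimes z_i^{\deg}$ define a continuous representation $\pi_1(U)\to G_n(\BB^\wedge_\mm)$, in which $\Fr_w$ has the same characteristic polynomial as $x_w$. By Chebotarev, all its characteristic polynomials have coefficients in $\TT^\wedge_\mm$. Its determinant therefore descends to $\TT^\wedge_\mm$ (\cite[Cor.~1.14]{Che}). The image of this determinant over $A$ is continuous (\cite[\S2.30]{Che}) and is the required $D$.
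\end{proof}

\section{$L$-functions of determinants}\label{sec:galois}

In this section and the next we fix a determinant $D$ as in (a) and put $\theta=\theta_D$. Let $\Gamma_1$ be a finite quotient of $\pi_1(U)$ through which $D$ factors, and choose $\alpha>1$ such that $I_v^\alpha$ is trivial in $\Gamma_1$ for all $v\in S$. The case $n=1$ is class field theory, so we assume $n\geq2$ and put $m=n-1$. The facts about determinants that we need are proved in Appendix~\ref{app}.

\subsection{Choice of characters}

By weak approximation, we can choose a character $\psi$ of $\A/F$ such that $\psi_v$ is trivial on $\pp_v$ but not on $\OO_v$, for each $v\in S$. Let $\nu_w$ be the largest integer such that $\psi_w$ is trivial on $\pp_w^{-\nu_w}$. We write local factors as functions of $t=q^{-s}$, and form them with $\psi_w$ and the self-dual measure. Following \cite{Del}, put
$$\varepsilon_0(V,t)=\varepsilon(V,t)\det(-t^{d_w}\Fr_w\mid V^{I_w}).$$

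For $v\in S$, choose a character $\chi_v$ of $F_v^\times$ of $p$-power order with Swan conductor greater than $2\alpha$. By a theorem of Deligne and Henniart (\cite[Th.~4.6]{DH}) there is $c_v\in F_v^\times$ such that
\begin{equation}\label{eq:DH}
\varepsilon(V\otimes\chi_v,t)=\det V(c_v)\,\big(\varepsilon(\chi_v,1)\,t^{\deg c_v}\big)^{\dim V}
\end{equation}
for every representation $V$ of the Weil group of $F_v$ that is trivial on $I_v^\alpha$. These choices depend only on $X$, $S$ and $\alpha$.

We may replace $\OO$ by a finite unramified extension. Indeed, given an eigenfunction as in (b) over the extended ring, its coordinates in an $\OO$-basis are $A$-valued eigenfunctions, and one of them takes a unit value because $A$ is local. So we assume that $\psi$ and the $\chi_v$ take values in the maximal unramified subring $\OO_0$ of $\OO$. The Gauss sum $\varepsilon(\chi_v,1)$ then lies in $\OO^\times$, since its product with its complex conjugate is a power of $q$.

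\subsection{The case of characteristic zero}

Let $\Sigma$ be a finite set of places of $U$ containing those with $\nu_w\neq0$, and let $U'=U\smallsetminus\Sigma$. We write $H^i_c$ and $H^i$ for the cohomology of $U'_{\overline{\mathbb F}_q}$, and $\Fr$ for the geometric Frobenius acting on it. Call a continuous representation of $\pi_1(U')$ \emph{$\chi$-isotypic} if $I_v^\alpha$ acts by $\chi_v$ for every $v\in S$.

\begin{lemma}\label{lem:projective}
Let $\Lambda$ be an $\OO_0$-algebra that is finitely generated as a module, not necessarily commutative. Let $V$ be a $\chi$-isotypic representation on a finitely generated projective right $\Lambda$-module. Then $H^1_c(V)$ and $H^1(V)$ are finitely generated projective $\Lambda$-modules, and their formation commutes with $-\otimes_\Lambda N$ for all finitely generated left modules $N$.
\end{lemma}

\begin{proof}
Some element of the geometric fundamental group acts on $V\otimes_\Lambda N$ by a nontrivial $p$-power root of unity, so $H^0$ and $H^2_c$ vanish. Since $U'$ is affine, $H^0_c$ and $H^2$ vanish too. Hence $N\mapsto H^1_c(V\otimes_\Lambda N)$ is exact. It is therefore the tensor product with $H^1_c(V)$, and this finitely generated module is flat. The same argument applies to $H^1$.
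\end{proof}

For $w\in\Sigma$, let $J_w$ be the kernel of $I_w\to\ZZ_\ell(1)$ and let $s_w\in I_w$ generate the quotient topologically. On the $J_w$-invariants of a representation, define
$$\Phi_{w,0}=\Fr_w,\qquad\Phi_{w,1}=\Fr_w\,(1+s_w+\dots+s_w^{q_w-1}).$$
These operators are invertible because $s_w$ is unipotent modulo $\ell$, and they satisfy $\Phi_{w,1}(s_w-1)=(s_w-1)\Phi_{w,0}$. For an $\ell$-adic representation $V$ of the Weil group of $F_w$, put
$$Q_{w,i}(V)=\det(1-t^{-d_w}\Phi_{w,i}^{-1}\mid V^{J_w}).$$
The kernel of $s_w-1$ on $V^{J_w}$ is $V^{I_w}$. Its cokernel is $V_{I_w}$, on which $\Phi_{w,1}$ acts as $q_w\Fr_w$. It follows that
\begin{equation}\label{eq:gamma}
\gamma(V,t):=\varepsilon(V,t)\frac{L_w(V^\vee,q^{-1}t^{-1})}{L_w(V,t)}=\varepsilon_0(V,t)\frac{Q_{w,0}(V)}{Q_{w,1}(V)}.
\end{equation}
Put $b_w(V)=\Sw_w(V)+(\nu_w+1)\dim V$. If $V_1$ is unramified at $w$, then \cite[5.5.3]{Del} gives
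\begin{equation}\label{eq:unram}
\varepsilon_0(V_1\otimes V,t)=\varepsilon_0(V,t)^{\dim V_1}\det V_1(\Fr_w)^{b_w(V)}.
\end{equation}

Now let $V$ be a $\chi$-isotypic $\Ql$-representation of $\pi_1(U')$. Let $L(V,t)$ be its Euler product over $U'$, and let $\tilde L(V,t)=L(V^\vee,q^{-1}t^{-1})$. The trace formula and Poincar\'e duality give
\begin{equation}\label{eq:trace}
L(V,t)=\det(1-t\Fr\mid H^1_c(V)),\qquad \tilde L(V,t)=\det(1-t^{-1}\Fr^{-1}\mid H^1(V)).
\end{equation}
The product formula (\cite{Del} for finite image, \cite[Th.~3.2.1.1]{Lau} in general) reads
\begin{equation}\label{eq:product}
\delta(V,t):=\det(-t\Fr\mid H^1_c(V))=\prod_{v\in S\cup\Sigma}\varepsilon_0(V_v,t).
\end{equation}
The Euler factors at $S$ are trivial, so by \eqref{eq:gamma} Grothendieck's functional equation becomes
\begin{equation}\label{eq:FE0}
L(V,t)\prod_{w\in\Sigma}Q_{w,1}(V)=\delta(V,t)\,\tilde L(V,t)\prod_{w\in\Sigma}Q_{w,0}(V).
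\end{equation}
Finally, let $V_1$ be a representation of $\Gamma_1$ and let $V_2$ be $\chi$-isotypic. Applying \eqref{eq:DH} and \eqref{eq:unram} to the factors of \eqref{eq:product}, we obtain
\begin{equation}\label{eq:twist}
\delta(V_1\otimes V_2,t)=\delta(V_2,t)^{\dim V_1}\prod_{v\in S}\det V_1(c_v)^{\dim V_2}\prod_{w\in\Sigma}\det V_1(\Fr_w)^{b_w(V_2)}.
\end{equation}

\subsection{The functional equation}\label{sec:FE}

Let $T$ be a commutative local $\OO$-algebra that is finite free as a module, and let $\sigma:\pi_1(U')\to G_m(T)$ be $\chi$-isotypic, with residual representation $\bar\sigma$. The $T$-modules $H^1_c(\sigma)$ and $\sigma^{J_w}$ are free and compatible with base change, so $\delta(\sigma,t)$ is defined and is a unit of $T[t^{\pm1}]$. The Swan conductor depends only on the dimensions of the invariants under pro-$p$ subgroups. Hence every specialization of $\sigma$ to a field has the same $b_w$ as $\bar\sigma$.

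We define the following series, with coefficients in $\HH\otimes T$:
\begin{align*}
L&=\prod_{w\in U'}\det\big(1-t^{d_w}x_w\otimes\sigma(\Fr_w)\big)^{-1},\\
\tilde L&=\prod_{w\in U'}\det\big(1-(qt)^{-d_w}(x_w\otimes\sigma(\Fr_w))^{-1}\big)^{-1},\\
Q_i&=\prod_{w\in\Sigma}\det\big(1-t^{-d_w}(x_w\otimes\Phi_{w,i})^{-1}\mid\HH^n\otimes\sigma^{J_w}\big),\\
\EE&=\delta(\sigma,t)^n\prod_{w\in\Sigma}\det(x_w)^{b_w(\bar\sigma)}.
\end{align*}
Thus $L$ is a power series in $t$, and $\tilde L$ is a power series in $t^{-1}$. The $Q_i$ are polynomials in $t^{-1}$. All of these have constant term $1$, while $\EE$ is a unit times a power of $t$.

Put $B=A\otimes T$, and write $\theta$ also for the induced map $\HH\otimes T\to B$. The restriction of $D$ to $\Gamma_1$ is a character, which we can evaluate at $c_v$ by class field theory. Put
$$\kappa_1=\prod_{v\in S}D(c_v)^m\in A^\times.$$

\begin{prop}\label{prop:FE}
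The series $\theta(L)$ and $\theta(\tilde L)$ are Laurent polynomials, and
$$\theta(L)\,\theta(Q_1)=\kappa_1\,\theta(\EE)\,\theta(\tilde L)\,\theta(Q_0).$$
\end{prop}

\begin{proof}
Let $\sigma_B=\sigma\otimes_TB$ and let $\Gamma_2\subset G_m(B)$ be its image, a finite group. The groups $I_v^\alpha$ map to scalars in $\Gamma_2$ that are $p$-power roots of unity of $\OO_0$. Let $\Lambda_2$ be the direct factor of $\OO_0[\Gamma_2]$ on which they act by the $\chi_v$, and put
$$\Lambda=\OO_0[\Gamma_1]\otimes_{\OO_0}\Lambda_2 .$$
This is a direct factor of $\OO_0[\Gamma_1\times\Gamma_2]$. Its simple modules over $\Ql$ are tensor products $V=V_1\otimes V_2$ as in \eqref{eq:twist}. The group $\pi_1(U')$ acts on $\Lambda$ by left multiplication, and this action is $\chi$-isotypic.

We apply Proposition~\ref{prop:K1} to the bimodule $\sfM=B[\Gamma_1]\otimes_B\sigma_B$. To an endomorphism $f$ of a finitely generated projective $\Lambda((t))$-module, it attaches values $\det_V(f)$ and $\Delta(f)\in B((t))$, both multiplicative in direct sums. For regular endomorphisms, an identity between the $\det_V$ that holds for all $V$ also holds for $\Delta$. Every endomorphism below is regular, because it is either invertible or a polynomial in $t$ or in $t^{-1}$ with constant term $1$.

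Consider first the element $\prod_{w\in U'}(1-t^{d_w}\Fr_w)^{-1}$ of $\Lambda[[t]]$, with the factors in a fixed order. Its $\det_V$ is $L(V,t)$, and its $\Delta$ is $\theta(L)$ by \eqref{eq:onevariable}. By \eqref{eq:trace} and Lemma~\ref{lem:projective}, the endomorphism $1-t\Fr$ of $H^1_c(\Lambda)$ has the same $\det_V$. Hence
\begin{equation}\label{eq:LDelta}
\theta(L)=\Delta\big(1-t\Fr\mid H^1_c(\Lambda)\big),
\end{equation}
which is a polynomial. The same argument in the variable $t^{-1}$ gives
$$\theta(\tilde L)=\Delta\big(1-t^{-1}\Fr^{-1}\mid H^1(\Lambda)\big).$$

Now substitute \eqref{eq:twist} into \eqref{eq:FE0}. Each of the remaining factors is also of the form $\det_V(f)$.
\begin{itemize}
\item For $\prod_wQ_{w,i}(V)$, take the direct sum of the $1-t^{-d_w}\Phi_{w,i}^{-1}$ on $\Lambda^{J_w}$. Then $\Delta(f)=\theta(Q_i)$ by \eqref{eq:onevariable}.
\item For $\delta(V_2,t)^{\dim V_1}$, take $1\otimes(-t\Fr)$ on $\OO_0[\Gamma_1]\otimes_{\OO_0} H^1_c(\Lambda_2)$. Then $\Delta(f)$ is the image of $\delta(\sigma,t)^n$, by Lemmas~\ref{lem:projective} and~\ref{lem:matrices}.
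\item For $\det V_1(\gamma)^{\dim V_2}$ with $\gamma\in\Gamma_1$, take $\gamma\otimes1$ on $\Lambda$. Then $\Delta(f)=D(\gamma)^m$.
\item For $\det V_1(\Fr_w)^{\Sw_w(V_2)}$, let $I$ be the image of $I_w$ in $\Gamma_2$. Let $\mathsf S$ be its Swan module, which is projective over $\ZZ_\ell[I]$. The dimension of $\mathsf S\otimes_{\ZZ_\ell[I]}N$ is the Swan conductor of $N$, for $N$ over a field of characteristic $0$ or $\ell$ (\cite[\S19]{Ser}). Take $\Fr_w\otimes1$ on $\OO_0[\Gamma_1]\otimes_{\OO_0}(\mathsf S\otimes_{\ZZ_\ell[I]}\Lambda_2)$. Then $\Delta(f)=D(\Fr_w)^{\Sw_w(\bar\sigma)}$.
\end{itemize}
Since $D(\Fr_w)=\theta(\det x_w)$, Proposition~\ref{prop:K1} turns \eqref{eq:FE0} into the stated identity.
\end{proof}

\subsection{The missing Euler factors}\label{sec:euler}

Let $\Xi$ be the disjoint union of $\Gamma_1$ and the set of places of $U$. Map it onto $\Gamma_1$ by the identity and by $w\mapsto\Fr_w$. Let $\RR_0$ be the ring of Theorem~\ref{thm:free} for this set. Let $\RR$ be obtained from $\RR_0\otimes_\ZZ\OO$ by inverting the determinants of the generic matrices. It is a subring of the coordinate ring of $G_n^{\Xi}$ over $\OO$.

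The characteristic polynomials of the generic matrices indexed by places define a homomorphism $\HH\to\RR$. The determinant $D$ defines a homomorphism $\RR\to A$ that extends $\theta$, and we denote it by $\theta$ as well.

A \emph{complex point} is a pair $(x,\tau)$, where $x\in G_n(\C)^{\Xi}$ and $\tau:T\to\C$ is an $\OO$-algebra homomorphism. At such a point we write $\sigma_\tau$ for the specialization of $\sigma$, and we regard $x_w$ as an unramified representation of the Weil group of $F_w$.

\begin{prop}\label{prop:euler}
There is a polynomial $\hat L\in(\RR\otimes T)[t]$ with $\theta(\hat L)=\theta(L)$ whose value at every complex point $(x,\tau)$ is divisible by $\prod_{w\in\Sigma}L_w(x_w\otimes\sigma_\tau,t)^{-1}$.
\end{prop}

\begin{proof}
Keep the notation of the previous proof and let $\sfP=H^1_c(\Lambda)$. Let $j:U'\to X$ be the inclusion and let $N$ be a finitely generated left $\Lambda$-module. Since $H^0(N)=0$, the cohomology sequence of $j_!N\to j_*N$ gives an injection
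$$\bigoplus_{w\in\Sigma}(N^{I_w})^{\oplus d_w}\hookrightarrow H^1_c(N)=\Hom_\Lambda(\sfP^*,N),$$
where $\sfP^*$ is the dual left module. This injection is functorial in $N$ and commutes with $\Fr$. On the left, $\Fr$ permutes the $d_w$ summands cyclically and $\Fr^{d_w}$ acts as $\Fr_w$. The functor $N\mapsto N^{I_w}$ is represented by $\Lambda/\Lambda(I_w-1)$. So by Yoneda's lemma we have a Frobenius-equivariant surjection
$$\sfP^*\twoheadrightarrow\bigoplus_{w\in\Sigma}\big(\Lambda/\Lambda(I_w-1)\big)^{\oplus d_w}.$$
Adjoin $t$ and take the cokernel of $1-t\Fr$ on the right. We obtain a surjection
$$\sfP^*[t]\twoheadrightarrow\mathsf Q=\bigoplus_{w\in\Sigma}\Lambda[t]/\mathfrak J_w$$
that kills the image of $1-t\Fr$. Here $\mathfrak J_w$ is the left ideal generated by $1-t^{d_w}\Fr_w$ and by the elements $i-1$ with $i\in I_w$.

Add a complement to $\sfP^*[t]$ to obtain a free module $E$. Extend $1-t\Fr$ by the identity to an endomorphism $f$ of $E$, and extend the surjection by zero to $\beta:E\to\mathsf Q$. Then $\beta f=0$. Let $\beta':E'=\Lambda[t]^\Sigma\to\mathsf Q$ be the natural surjection. Each of $\beta$ and $\beta'$ factors through the other. Hence both $(\beta,0)$ and $(0,\beta')$ differ from $(\beta,\beta')$ by a unipotent automorphism of $E\oplus E'$. It follows that $f\oplus1$ is conjugate to an endomorphism $g$ with $(0,\beta')g=0$.

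View $g$ as a matrix acting on row vectors. Then for each $w\in\Sigma$, every entry of the column indexed by $w$ lies in $\mathfrak J_w$, so it has the form
\begin{equation}\label{eq:column}
\lambda_0(1-t^{d_w}\Fr_w)+\sum_r\lambda_r(i_r-1),\qquad \lambda_r\in\Lambda[t],\ i_r\in I_w .
\end{equation}
Moreover $\Delta(g)=\theta(L)$ by \eqref{eq:LDelta}.

The value $\Delta(g)$ is computed by applying $\Lambda\to M_m(B[\Gamma_1])$ to the entries of $g$ and then applying $D$. Every element in the image of $\Lambda$ lifts to $M_m(T\{\Xi\})$, where $T\{\Xi\}$ is the free algebra. We lift the entries of $g$ in this way, subject to one rule: an entry \eqref{eq:column} is lifted to
$$\hat\lambda_0\big(1-t^{d_w}x_w\,\sigma(\Fr_w)\big)+\sum_r\hat\lambda_r\big(\sigma(i_r)-1\big),$$
where $\hat\lambda_r$ lifts $\lambda_r$ and $x_w$ stands for the variable indexed by $w$. This is a lift because $I_w$ is trivial in $\Gamma_1$. Let $\hat g$ be the resulting matrix, and let $\hat L$ be its determinant after substituting the generic matrices. By Lemma~\ref{lem:matrices}, we have $\hat L\in(\RR\otimes T)[t]$ and $\theta(\hat L)=\Delta(g)$.

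At a complex point, $\hat g$ acts on column vectors with entries in $(\C^n\otimes\sigma_\tau)[t]$. On the subspace $\C^n\otimes\sigma_\tau^{I_w}$ of the slot indexed by $w$, it factors through the endomorphism $1-t^{d_w}x_w\otimes\sigma_\tau(\Fr_w)$ of that subspace. Different places occupy different slots. So $\det\hat g$ is divisible by the product of the determinants of these endomorphisms, as claimed.
\end{proof}

\section{Automorphy of $\theta_D$}\label{sec:converse}

In this section we prove (a)$\Rightarrow$(b). We write down two Fourier series, invariant under opposite unipotent subgroups, and show that they are proportional.

Let $N_r\subset G_r$ be the upper unipotent subgroup, on which $\psi$ defines a generic character in the usual way. Let $w_r$ be the antidiagonal permutation matrix, and put $\io{h}={}^th^{-1}$.

\subsection{Two Fourier series}

Shintani's formula (\cite{Shi}) expresses the spherical Whittaker function as a Schur polynomial in the Satake parameter times a power of $\sqrt q$. It therefore defines a universal Whittaker function
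$$W=\prod_{w\in U}W_w:G_n(\A^S)\to\HH,$$
where we translate $W_w$ on the left by a diagonal matrix if $\nu_w\neq0$. This function is left $(N_n(\A^S),\psi)$-equivariant and right $K^S$-invariant. Each Hecke operator acts on it by multiplication, and it takes the value $1$.

For $v\in S$, let $\II_v\subset G_m(F_v)$ be the standard pro-$p$ Iwahori subgroup and let $\varpi_v$ be a uniformizer. Define a character of $\II_v$ by
$$\lambda_v(k)=\psi_v(k_{1,2}+\dots+k_{m-1,m}+\varpi_v^{-1}k_{m,1})\,\chi_v(\det k)^{-1},$$
omitting the first factor if $m=1$. Let $f_v$ be the function on $G_m(F_v)$ supported on $N_m(F_v)\II_v$ with $f_v(uk)=\psi_v(u)\lambda_v(k)$. Put
$$f=\prod_{v\in S}f_v,\qquad \tilde f(h)=f(a^{-1}w_m\io{h}),\qquad a=\big((-1)^mc_v^n\big)_{v\in S}\in F_S^\times .$$

Fix $g\in G_n(\A^S)$. Let $\Sigma$ be the set of places $w\in U$ with $\nu_w\neq0$ or $g_w\notin G_n(\OO_w)$. For $h\in G_m(\A)$ define
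$$\xi(h)=f(h_S)\,W\big(\diag(h^S,1)g\big),\qquad \tilde\xi(h)=\tilde f(h_S)\,W\big(w_n\diag(\io{h^S},1)g\big).$$
Under $N_m(\A)$ these functions transform by $\psi$ and $\psi^{-1}$ respectively.

\begin{lemma}\label{lem:support}
The functions $\xi$ and $\tilde\xi$ vanish for $\deg h\ll0$. In each degree, their supports are compact modulo $N_m(\A)$.
\end{lemma}

\begin{proof}
Let $\diag(y_1,\dots,y_m)$ be the diagonal part in the Iwasawa decomposition of an element of the support, and put $y_{m+1}=1$. At $v\in S$ the valuations of the $y_i$ are bounded. At $w\in U$, equivariance and smoothness bound the valuation of $y_i/y_{i+1}$ from below, and the bound is $0$ for $w\in U'$. So the divisors of the $y_i$ are bounded below by a fixed divisor. This leaves finitely many possibilities for them in each degree.
\end{proof}

We can therefore define $\HH$-valued functions on $G_m(F)\backslash G_m(\A)$ by the locally finite sums
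$$\Theta_g(h)=\sum_{\gamma\in N_m(F)\backslash G_m(F)}\xi(\gamma h),\qquad \tilde\Theta_g(h)=\sum_{\gamma\in N_m(F)\backslash G_m(F)}\tilde\xi(\gamma\,\io{h}).$$
For $w\in\Sigma$, choose a compact open subgroup $K'_w$ with $\diag(K'_w,1)\subset g_wG_n(\OO_w)g_w^{-1}$, and put
$$K'=\prod_{v\in S}\II_v\times\prod_{w\in\Sigma}K'_w\times\prod_{w\in U'}G_m(\OO_w).$$
Both $\Theta_g$ and $\tilde\Theta_g$ transform on the right under $K'$ by the character $\lambda=\prod_{v\in S}\lambda_v$. Define
$$\kappa_0=\prod_{v\in S}\big(\chi_v(c_v)\,q^{\deg(c_v)/2}\,\varepsilon(\chi_v,1)^{-1}\big)^{mn}\in\OO^\times.$$
Neither $\kappa_0$ nor $\kappa_1$ depends on $g$. The next three subsections prove the following.

\begin{thm}\label{thm:voronoi}
For all $g\in G_n(\A^S)$ we have $\kappa_0\,\theta(\Theta_g(1))=\kappa_1\,\theta(\tilde\Theta_g(1))$.
\end{thm}

\subsection{The family of twists}

Fix an id\`ele $z_0$ of positive degree. Let $\CC$ be the $\OO$-module of functions $\varphi:G_m(F)\backslash G_m(\A)/z_0^\ZZ\to\OO$ such that $\varphi(hk)=\lambda(k)^{-1}\varphi(h)$ for $k\in K'$.

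\begin{lemma}\label{lem:twists}
The module $\CC$ is free of finite rank and consists of cusp forms. If a cuspidal representation $\tau$ contributes to $\CC\otimes\C$, then $\sigma_\tau$ is a $\chi$-isotypic representation of $\pi_1(U')$ whose reduction modulo $\ell$ is absolutely irreducible.
\end{lemma}

\begin{proof}
For $m=1$ this is class field theory, so let $m\geq2$ and $v\in S$. Any proper parabolic subgroup of $G_m(F_v)$ is conjugate under $\II_v$ to one that contains the diagonal torus. The unipotent radical of the latter contains one of the root groups $(1,2),\dots,(m-1,m),(m,1)$. Hence $\lambda_v$ is nontrivial on the intersection of $\II_v$ with the unipotent radical of any proper parabolic subgroup, and all constant terms of elements of $\CC$ vanish. By \cite{Har}, these functions are supported on a fixed finite set of double cosets.

The representation $\tau_v\otimes\chi_v^{-1}$ contains an affine generic character of $\II_v$. It is therefore simple supercuspidal, and its parameter is irreducible with Swan conductor $1$ (\cite[\S9]{GR}, \cite{BH}). All slopes of this parameter equal $1/m<\alpha$, so $I_v^\alpha$ acts on $\sigma_\tau$ by $\chi_v$. Slopes are preserved by reduction modulo $\ell$. So a constituent of dimension $m'$ of the reduced parameter has Swan conductor $m'/m$. This number is an integer (\cite[\S19]{Ser}), which forces $m'=m$.
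\end{proof}

The spherical Hecke operators of $G_m$ at the places of $U'$ generate a finite flat reduced $\OO$-algebra of endomorphisms of $\CC$. Let $T$ be one of its local factors and let $\CC_T$ be the corresponding summand of $\CC$. The homomorphisms $T\to\C$ correspond to the representations $\tau$ that contribute to $\CC_T\otimes\C$.

By Chebotarev, the trace of $\prod_\tau\sigma_\tau$ takes values in $T$. A residually absolutely irreducible representation with traces in a complete local ring with finite residue field descends to that ring (\cite[Th.~2]{Car}). So there is a $\chi$-isotypic representation $\sigma:\pi_1(U')\to G_m(T)$ that specializes to each $\sigma_\tau$. We apply Section~\ref{sec:galois} to this $\sigma$.

\subsection{Zeta integrals: the universal case}

Give $K'$ volume $1$. The groups $G_m(F)\cap hK'h^{-1}$ are finite $p$-groups because $\II_v$ is pro-$p$. So every $K'$-orbit in $G_m(F)\backslash G_m(\A)$ has volume in $p^\ZZ$. Put $y=q^{1/2}t$, so that $y^{\deg h}=|\det h|^{s-1/2}$. For $\varphi\in\CC$, define formal series by integrating over $G_m(F)\backslash G_m(\A)$ one degree at a time:
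$$Z(\varphi)=\int\Theta_g(h)\varphi(h)y^{\deg h}\,dh,\qquad \tilde Z(\varphi)=\int\tilde\Theta_g(h)\varphi(h)y^{\deg h}\,dh .$$
By Lemma~\ref{lem:support}, each coefficient is a finite sum. Let $M$ be the $T$-module $\Hom_\OO(\CC_T,\OO)$. Restricting to $\CC_T$, we obtain
$$Z\in(\HH\otimes M)((t)),\qquad\tilde Z\in(\HH\otimes M)((t^{-1})).$$
Put $\Psi=L^{-1}Z$ and $\tilde\Psi=\tilde L^{-1}\tilde Z$.

\begin{prop}\label{prop:universal}
\leavevmode
\begin{enumerate}[label=\textup{\alph*)}]
\item The series $Q_1\tilde\Psi$ and $\kappa_0\,\EE\,Q_0\Psi$ are equal to the same Laurent polynomial $\Omega$.
\item The series $\hat L\Psi\in(\RR\otimes M)((t))$ is a Laurent polynomial.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(x,\tau)$ be a complex point such that the principal series with Satake parameter $x_w$ is irreducible for each $w\in\Sigma$. This is a Zariski dense condition on $x$. Let $\varphi\in\CC_T\otimes\C$ be a factorizable vector of $\tau$. An element of $\HH\otimes M$ or of $\RR\otimes M$ is zero if it vanishes at all such pairs $(x,\varphi)$. So we begin by computing at one of them.

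Write $W'=\prod_vW'_v$ for the $\psi^{-1}$-Whittaker function of $\varphi$. Unfolding in each degree gives
$$Z(\varphi)=\int\xi(h)W'(h)y^{\deg h}dh,\qquad \tilde Z(\varphi)=\int\tilde\xi(h)W'(w_m\io{h})y^{-\deg h}dh,$$
where the integrals are now over $N_m(\A)\backslash G_m(\A)$. Both are Euler products. By the unramified computation, the factors at the places of $U'$ give $L$ and $\tilde L$. Hence $\Psi$ and $\tilde\Psi$ specialize to the products of the local integrals $\Psi_v$ and $\tilde\Psi_v$ over $v\in S\cup\Sigma$.

For $w\in\Sigma$ these are the Rankin--Selberg integrals of \cite[Th.~2.7]{JPSS}. By the multiplicativity of the local factors (\cite[Th.~3.1 and \S9]{JPSS}), they are the expansions of rational functions satisfying
\begin{equation}\label{eq:local}
\Psi_w\in L_w(x_w\otimes\sigma_\tau,t)\,\C[t^{\pm1}],\qquad \tilde\Psi_w=\omega_{\tau,w}(-1)^m\,\gamma(x_w\otimes\sigma_{\tau,w},t)\,\Psi_w .
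\end{equation}
For $v\in S$ both integrals are Laurent polynomials. The change of variables $h\mapsto a_v^{-1}w_m\io{h}$ gives
$$\tilde\Psi_v=\omega_{\tau,v}(a_v)\,y^{m\deg a_v}\,\Psi_v=\omega_{\tau,v}(-1)^m\big(\omega_{\tau,v}(c_v)\,y^{m\deg c_v}\big)^n\,\Psi_v .$$
Applying \eqref{eq:DH} to $\sigma_{\tau,v}\otimes\chi_v^{-1}$, we find
$$\prod_{v\in S}\big(\omega_{\tau,v}(c_v)\,y^{m\deg c_v}\big)^n=\kappa_0\prod_{v\in S}\varepsilon_0(\sigma_{\tau,v},t)^n .$$
The product of the signs $\omega_{\tau,v}(-1)$ over $S\cup\Sigma$ is $1$. So \eqref{eq:gamma}, \eqref{eq:unram} and \eqref{eq:product} give an equality of rational functions
$$Q_1\tilde\Psi=\kappa_0\,\EE\,Q_0\Psi\qquad\text{at }(x,\varphi).$$
Since $\sigma_\tau^{I_w}\subset\sigma_\tau^{J_w}$, the specialization of $Q_0$ is divisible in $\C[t^{\pm1}]$ by $\prod_wL_w(x_w\otimes\sigma_\tau,t)^{-1}$. By \eqref{eq:local} the right side is then a Laurent polynomial. Hence the two formal expansions agree coefficient by coefficient at every pair $(x,\varphi)$, and so they agree over $\HH\otimes M$. One of them has degrees bounded above and the other has degrees bounded below. This proves a).

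By Proposition~\ref{prop:euler} and \eqref{eq:local}, the series $\hat L\Psi$ specializes to a Laurent polynomial at each $(x,\varphi)$. Multiplication by $Q_0$ does not change the top degree of a Laurent polynomial. So these top degrees are bounded by that of $\hat L\cdot Q_0\Psi$, which is a Laurent polynomial over $\RR\otimes M$ by a). The coefficients of $\hat L\Psi$ above this bound vanish at every $(x,\varphi)$, so they are zero. This proves b).
\end{proof}

\subsection{Zeta integrals: the case of finite $A$}

\begin{proof}[Proof of Theorem~\ref{thm:voronoi}]
Apply $\theta$ to all the series above, and omit it from the notation. Since $\hat L$ and $L$ now coincide, Proposition~\ref{prop:universal}~b) shows that $Z=L\Psi$ is a Laurent polynomial. Part a) gives
$$\kappa_0\,\EE\,Q_0Z=L\,\Omega,\qquad Q_1\tilde Z=\tilde L\,\Omega .$$
By Proposition~\ref{prop:FE}, both $L$ and $\tilde L$ are Laurent polynomials, and
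$$\kappa_0\,\EE\,Q_0Q_1Z=L\,Q_1\,\Omega=\kappa_1\,\EE\,Q_0\,\tilde L\,\Omega=\kappa_1\,\EE\,Q_0Q_1\tilde Z .$$
Both $Z$ and $\tilde Z$ lie in $(A\otimes M)((t^{-1}))$, on which $\EE Q_0Q_1$ acts invertibly. Hence $\kappa_0Z=\kappa_1\tilde Z$. As $T$ was an arbitrary local factor, we have $\kappa_0Z(\varphi)=\kappa_1\tilde Z(\varphi)$ for all $\varphi\in\CC$.

If $\lambda$ is nontrivial on the $p$-group $G_m(F)\cap K'$, then $\Theta_g(1)=\tilde\Theta_g(1)=0$. Otherwise there is a function $\varphi\in\CC$ supported on $G_m(F)z_0^\ZZ K'$ with $\varphi(1)=1$. The constant coefficients of $Z(\varphi)$ and $\tilde Z(\varphi)$ are $\Theta_g(1)$ and $\tilde\Theta_g(1)$, multiplied by the same power of $p$. The theorem follows.
\end{proof}

\subsection{Proof of automorphy}

Define $u:G_n(\A^S)\to A$ by $u(g)=\theta(\Theta_g(1))$. This function is right $K^S$-invariant, and $\HH$ acts on it through $\theta$. Write $W_\theta=\theta\circ W$. By Theorem~\ref{thm:voronoi},
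\begin{equation}\label{eq:two}
u(g)=\sum_\gamma f(\gamma)\,W_\theta\big(\diag(\gamma,1)g\big)=\frac{\kappa_1}{\kappa_0}\sum_\gamma\tilde f(\gamma)\,W_\theta\big(w_n\diag(\io{\gamma},1)g\big),
\end{equation}
with both sums over $N_m(F)\backslash G_m(F)$. Let $K_S(r)\subset G_n(F_S)$ be the principal congruence subgroup of level $\prod_{v\in S}\pp_v^r$, and let $\Gamma(r)=G_n(F)\cap K_S(r)$. For a column vector $b$ of length $m$, put $e(b)=\left(\begin{smallmatrix}1_m&b\\0&1\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:invariance}
There is an $r\geq1$, depending only on $f$ and $\tilde f$, such that $u$ is left invariant under $\Gamma(2r)$.
\end{lemma}

\begin{proof}
The function $f$ is right invariant under an open subgroup. So the first sum in \eqref{eq:two} is invariant under $\diag(\gamma_0,1)$ whenever $\gamma_0\in G_m(F)$ is close enough to $1$ at $S$.

For $b\in F^m$, replacing $g$ by $e(b)g$ multiplies the term indexed by $\gamma$ in the first sum by $\prod_{w\in U}\psi_w((\gamma b)_m)=\prod_{v\in S}\psi_v((\gamma b)_m)^{-1}$. The last row of $\gamma$ is bounded on the support of $f$, so this factor is $1$ if $b$ is small at $S$. In the same way, the second sum is invariant under $\io{e(b)}$ if $b$ is small at $S$. Choose $r$ such that $u$ is invariant under all elements of $\Gamma(r)$ of these three kinds.

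Every element of $\Gamma(2r)$ is a product $\io{e(b')}\diag(\gamma_0,d)\,e(b)$ of three elements of $\Gamma(2r)$. It remains to treat $\diag(1_m,d)$. Choose $b_1\in F$ of valuation exactly $r$ at each $v\in S$, and put $b_2=(d^{-1}-1)/b_1$, which has valuation at least $r$ there. In the last two coordinates we have
$$\begin{pmatrix}1&b_1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b_2&1\end{pmatrix}=\begin{pmatrix}1&0\\db_2&1\end{pmatrix}\begin{pmatrix}d^{-1}&0\\0&d\end{pmatrix}\begin{pmatrix}1&db_1\\0&1\end{pmatrix}.$$
So $u$ is invariant under $\diag(1_{m-1},d^{-1},d)$, and hence under $\diag(1_m,d)$.
\end{proof}

\begin{lemma}\label{lem:unit}
The values of $u$ generate the unit ideal of $A$.
\end{lemma}

\begin{proof}
Let $P_n\subset G_n$ be the mirabolic subgroup. Extend $f$ to $P_n(F_S)$ by $f(e(b)\diag(h,1))=\psi(b_m)f(h)$. The extension is left $(N_n(F_S),\psi)$-equivariant and right invariant under an open subgroup. Choose $g_0$ with $W(g_0)=1$, and for $h\in P_n(\A)$ put
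$$u'(h)=\sum_{\gamma\in N_n(F)\backslash P_n(F)}f(\gamma h_S)\,W_\theta(\gamma h^Sg_0).$$
This function is left $P_n(F)$-invariant, and it equals $u(h^Sg_0)$ when $h_S$ is close to $1$. Since $P_n(F)$ is dense in $P_n(F_S)$, every value of $u'$ is a value of $u$.

Now integrate $u'$ against $\psi^{-1}$ over $N_n(F)\backslash N_n(\A)$, with total volume $1$. The integral over the last column kills the terms with $\gamma\notin N_n(F)P_m(F)$. Continuing one column at a time leaves only the term $\gamma=1$. The result is $f(1)W_\theta(g_0)=1$. All volumes that occur are powers of $p$, so $1$ is an $\OO$-linear combination of values of $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $K_S=K_S(2r)$. By weak approximation, $G_n(\A)=G_n(F)\cdot(K_S\times G_n(\A^S))$. By Lemma~\ref{lem:invariance}, the rule $\gamma\cdot(k,g)\mapsto u(g)$ is a well-defined function on $Y(K_S)$. The algebra $\HH$ acts on it through $\theta$, and its values generate the unit ideal by Lemma~\ref{lem:unit}. The functions $f$ and $\tilde f$ depend only on $X$, $S$, $n$ and $\alpha$, and hence so does $K_S$. This proves (a)$\Rightarrow$(b). The other implications are Proposition~\ref{prop:easy}.
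\end{proof}

\section{Applications to pseudodeformation rings}

We return to a residual determinant $\bar D$ over $k$. Its deformations to finite local $\OO$-algebras with residue field $k$ are pro-represented by a profinite local ring $R_{\bar D}$, which is topologically generated by coefficients of characteristic polynomials (\cite[\S3.1]{Che}). By Chebotarev, $\HH$ has dense image in $R_{\bar D}$.

\subsection{Proof of Theorem~\ref{thm:RT}}

Let $\bar\rho$ be the semisimple representation over $\bar k$ with determinant $\bar D$. Choose $\alpha$ such that $\bar\rho$ is trivial on $I_v^\alpha$ for all $v\in S$. By \cite[Lem.~3.8]{Che}, every deformation of $\bar D$ factors through a quotient of $\pi_1(U)$ in which the image of $\ker\bar\rho$ is pro-$\ell$. The pro-$p$ groups $I_v^\alpha$ are trivial in this quotient. So Theorem~\ref{thm:main} gives a single $K_S$ such that $\theta_D$ factors through $\TT=\TT(K_S)$ for every deformation $D$ over a finite ring. The same is then true for any smaller $K_S$. Passing to the limit, we obtain the ideal $\mm$ and a continuous homomorphism of $\HH$-algebras $\TT^\wedge_\mm\to R_{\bar D}$.

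Conversely, each $\TT/\mm^j$ is finite, so it carries a determinant by Proposition~\ref{prop:easy}. By uniqueness, these determinants are compatible deformations of $\bar D$. They define a continuous homomorphism of $\HH$-algebras $R_{\bar D}\to\TT^\wedge_\mm$. The two maps are mutually inverse because $\HH$ has dense image on both sides.

Finally, $\TT$ is reduced, flat and of finite type over the excellent ring $\OO$. Its completions are therefore reduced and flat. \qed

\subsection{Eisenstein congruences}

Theorem~\ref{thm:RT} and \eqref{eq:B} identify $R_{\bar D}$ with the closed subring of $\BB^\wedge_\mm$ generated by Hecke operators. Hence infinitesimal deformations can force the existence of cusp forms, with no enlargement of $S$. We record the simplest case.

\begin{corollary}
Let $\bar\eta_1\neq\bar\eta_2$ be continuous characters $\pi_1(U)\to k^\times$, and let $\bar D$ be the determinant of $\bar\eta_1\oplus\bar\eta_2$. The following are equivalent.
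\begin{enumerate}[label=\textup{\alph*)}]
\item There is a cuspidal representation $\tau$ of $G_2(\A)$, unramified outside $S$, such that $\sigma_\tau$ has semisimplified reduction $\bar\eta_1\oplus\bar\eta_2$.
\item Some deformation of $\bar D$ over a finite ring is not the determinant of a sum of two characters.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose $\gamma_0$ with $\bar\eta_1(\gamma_0)\neq\bar\eta_2(\gamma_0)$. Suppose that a deformation over a complete local ring $R$ becomes the determinant of $\eta_1\oplus\eta_2$ over a finite extension ring, with $\eta_i$ lifting $\bar\eta_i$. By Hensel's lemma the values $\eta_i(\gamma_0)$ lie in $R$. The traces of $\gamma$ and $\gamma\gamma_0$ then determine $\eta_i(\gamma)$. So the $\eta_i$ are unique and take values in $R$.

In particular, b) fails if and only if the universal deformation is a sum of two characters. In that case a) fails, since $\sigma_\tau$ is irreducible. Conversely, if a) fails, then only tuples with $r=2$ contribute to $\BB^\wedge_\mm$. The universal deformation is then a sum of two characters over $\BB^\wedge_\mm$, and hence over its subring $R_{\bar D}$.
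\end{proof}

\appendix

\section{Specializing determinants}\label{app}

We give two ways of deducing an identity for a determinant from an identity in characteristic zero. Throughout, $\Gamma$ is a finite group and $D$ is an $n$-dimensional determinant of $\Gamma$ over a commutative ring $A$.

\subsection{Generic matrices}

Let $\ZZ\{\Xi\}$ be the free ring on a set $\Xi$. Its generic representation sends the variables to $n\times n$ matrices whose entries are independent indeterminates. Let $\RR_0$ be the subring of the polynomial ring on these indeterminates generated by the coefficients of the characteristic polynomials of all elements of $\ZZ\{\Xi\}$. The next result is due to Vaccarino and rests on work of Donkin and Zubkov.

\begin{thm}[{\cite[Th.~1.15]{Che}}]\label{thm:free}
The determinant of the generic representation is defined over $\RR_0$, and it is the universal $n$-dimensional determinant of $\ZZ\{\Xi\}$.
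\end{thm}

Given a surjection $\Xi\to\Gamma$, the determinant $D$ thus defines a ring homomorphism $\RR_0\to A$.

\begin{lemma}\label{lem:matrices}
For commutative $A$-algebras $B$, the law $D$ extends to maps $D:M_r(B[\Gamma])\to B$, functorial in $B$, with the following properties.
\begin{enumerate}[label=\textup{\alph*)}]
\item Let $B_0\to B$ be a homomorphism from a torsion-free commutative ring, and let $\hat f\in M_r(B_0\{\Xi\})$ lift $f$. Then the determinant of the $nr\times nr$ matrix obtained from $\hat f$ by substituting the generic matrices lies in $\RR_0\otimes_\ZZ B_0$, and its image in $B$ is $D(f)$.
\item We have $D(fg)=D(f)D(g)$ and $D(f\oplus g)=D(f)D(g)$. If $f\in M_r(B)$, then $D(f)=\det(f)^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat f$ be as in a) and let $z$ be a variable. Over $B_0\{\Xi\}[[z]]$, the matrix $1+z(\hat f-1)$ is uniquely the product of a lower unipotent matrix, a diagonal matrix $\diag(\hat e_1,\dots,\hat e_r)$ and an upper unipotent matrix. After substituting the generic matrices, its determinant is a polynomial in $z$ equal to $\prod_i\det(\hat e_i)$. Working modulo powers of $z$, we see that its coefficients lie in $\RR_0\otimes_\ZZ B_0$. Its image in $B[[z]]$ is $\prod_iD(e_i)$, where the $e_i$ come from the same factorization of $1+z(f-1)$.

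This image is thus a polynomial that depends only on $f$. Define $D(f)$ to be its value at $z=1$. Every $f$ has a lift with $B_0$ a polynomial ring over $\ZZ$, so $D(f)$ is always defined, and a) holds. The identities in b) follow by lifting, since they hold for ordinary determinants.
\end{proof}

Let $\gamma\in\Gamma$, and let $x\in G_n(A)$ be the companion matrix of its characteristic polynomial. For a square matrix $f$ of Laurent polynomials in one variable over $B$, we have
\begin{equation}\label{eq:onevariable}
D(f(\gamma))=\det f(x).
\end{equation}
Indeed, by b) we may clear the negative powers of the variable. Then a) applies, and the determinant of $f$ at one generic matrix is a universal polynomial in the coefficients of its characteristic polynomial.

If $f$ is an endomorphism of a finitely generated projective right $B[\Gamma]$-module, we extend it by the identity on a complement and put $D(f)=D(f\oplus1)$. By b), this does not depend on the complement or on the basis.

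\subsection{Identities in $K_1$}

Let $\OO_0$ be the ring of integers of a finite unramified extension of $\mathbb Q_\ell$, with residue field $k_0$, and suppose that $A$ is an $\OO_0$-algebra. Let $B$ be a commutative $A$-algebra of finite cardinality. Let $\Lambda$ be a direct factor of $\OO_0[G]$ for a finite group $G$. Let $\sfM$ be a $(\Lambda,B[\Gamma])$-bimodule over $\OO_0$ that is free of finite rank over $B[\Gamma]$.

Let $f$ be an endomorphism of a finitely generated projective right $\Lambda((t))$-module $\sfP$, and let $V$ be a simple $\Lambda\otimes_{\OO_0}\Ql$-module. Put
$$\textstyle\det_V(f)=\det(f\mid\sfP\otimes_\Lambda V)\in\Ql((t)),\qquad\Delta(f)=D(f\mid\sfP\otimes_\Lambda\sfM)\in B((t)).$$
Call $f$ \emph{regular} if it is invertible on the $k_0((t))$-vector space $\sfP/\ell\sfP$.

\begin{thm}[{\cite[Th.~1.7, Cor.~1.8]{CPT}}]\label{thm:SK1}
Let $\mathcal W$ be the ring of Witt vectors of an algebraically closed field of characteristic $\ell$. Then $SK_1(\mathcal W[G])=1$. That is, an element of $K_1(\mathcal W[G])$ is determined by its determinants on the irreducible representations of $G$ in characteristic zero.
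\end{thm}

More precisely, the cited results express $SK_1(\mathcal W[G])$ as a direct sum of tensor products of finite groups with $\mathcal W/(1-\phi)\mathcal W$, where $\phi$ is the Witt vector Frobenius. This quotient vanishes when the residue field is algebraically closed. For the residue field $\overline{\mathbb F}_\ell$, the theorem was proved earlier in \cite{IV}. Both papers build on work of Oliver.

\begin{prop}\label{prop:K1}
Let $f$ and $f'$ be regular endomorphisms of finitely generated projective right $\Lambda((t))$-modules. If $\det_V(f)=\det_V(f')$ for all $V$, then $\Delta(f)=\Delta(f')$.
\end{prop}

\begin{proof}
Let $\mathcal W$ be the ring of Witt vectors of an algebraic closure of $k_0((t))$. The Frobenius lift $t\mapsto t^\ell$ gives a homomorphism $\OO_0((t))\to\mathcal W$ that reduces modulo $\ell$ to the inclusion of $k_0((t))$. By d\'evissage on the finite $\OO_0$-module $B$, the induced map $B((t))\to B\otimes_{\OO_0}\mathcal W$ is injective.

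After extending scalars to $\mathcal W$, both $f$ and $f'$ are invertible by Nakayama's lemma. They therefore define classes in $K_1(\Lambda\otimes_{\OO_0}\mathcal W)$, which is a direct factor of $K_1(\mathcal W[G])$. These classes are equal by the hypothesis and Theorem~\ref{thm:SK1}.

By Lemma~\ref{lem:matrices}~b), tensoring with $\sfM$ and applying $D$ gives a homomorphism from the stable general linear group of $\Lambda\otimes_{\OO_0}\mathcal W$ to the abelian group $(B\otimes_{\OO_0}\mathcal W)^\times$. This homomorphism factors through $K_1$. So $\Delta(f)$ and $\Delta(f')$ have the same image in $B\otimes_{\OO_0}\mathcal W$, and they are equal.
\end{proof}

\begin{thebibliography}{BHKT}

\bibitem[BHKT]{BHKT} G.~B\"ockle, M.~Harris, C.~Khare and J.~Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. 223 (2019).

\bibitem[BK]{BK} G.~B\"ockle and C.~Khare, \emph{Mod $\ell$ representations of arithmetic fundamental groups II: a conjecture of A.~J.~de Jong}, Compos. Math. 142 (2006).

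\bibitem[BH]{BH} C.~Bushnell and G.~Henniart, \emph{Langlands parameters for epipelagic representations of $\GL_n$}, Math. Ann. 358 (2014).

\bibitem[Car]{Car} H.~Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).

\bibitem[Che]{Che} G.~Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, London Math. Soc. Lecture Note Ser. 414 (2014).

\bibitem[CPT]{CPT} T.~Chinburg, G.~Pappas and M.~J.~Taylor, \emph{$K_1$ of a $p$-adic group ring II. The determinantal kernel $SK_1$}, J. Pure Appl. Algebra 219 (2015); arXiv:1303.5337.

\bibitem[CPS]{CPS} J.~Cogdell and I.~Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES 79 (1994).

\bibitem[dJ]{dJ} A.~J.~de Jong, \emph{A conjecture on arithmetic fundamental groups}, Israel J. Math. 121 (2001).

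\bibitem[Del]{Del} P.~Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349 (1973).

\bibitem[DH]{DH} P.~Deligne and G.~Henniart, \emph{Sur la variation, par torsion, des constantes locales d'\'equations fonctionnelles de fonctions $L$}, Invent. Math. 64 (1981).

\bibitem[Eme]{Eme} M.~Emerton, \emph{Completed cohomology and the $p$-adic Langlands program}, Proceedings of the ICM, Seoul, 2014.

\bibitem[FKP]{FKP} N.~Fakhruddin, C.~Khare and S.~Patrikis, \emph{Lifting and automorphy of reducible mod $p$ Galois representations over global fields}, Invent. Math. 228 (2022).

\bibitem[Gai]{Gai} D.~Gaitsgory, \emph{On de Jong's conjecture}, Israel J. Math. 157 (2007).

\bibitem[GLR]{GLR} D.~Gaitsgory, K.~Lin and W.~Reeves, \emph{On the excursion algebra}, arXiv:2602.11343.

\bibitem[GR]{GR} B.~Gross and M.~Reeder, \emph{Arithmetic invariants of discrete Langlands parameters}, Duke Math. J. 154 (2010).

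\bibitem[Har]{Har} G.~Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. 100 (1974).

\bibitem[HM]{HM} D.~Helm and G.~Moss, \emph{Converse theorems and the local Langlands correspondence in families}, Invent. Math. 214 (2018).

\bibitem[IV]{IV} D.~Izychev and O.~Venjakob, \emph{Galois invariants of $K_1$-groups of Iwasawa algebras}, arXiv:1006.5357.

\bibitem[JPSS]{JPSS} H.~Jacquet, I.~Piatetski-Shapiro and J.~Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

\bibitem[Laf]{Laf} L.~Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Lau]{Lau} G.~Laumon, \emph{Transformation de Fourier, constantes d'\'equations fonctionnelles et conjecture de Weil}, Publ. Math. IH\'ES 65 (1987).

\bibitem[MW]{MW} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Tracts in Math. 113 (1995).

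\bibitem[MT]{MT} G.~Moss and J.~Trias, \emph{Towards a theta correspondence in families for type II dual pairs}, arXiv preprint, December 2023.

\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Linear representations of finite groups}, Graduate Texts in Math. 42 (1977).

\bibitem[Shi]{Shi} T.~Shintani, \emph{On an explicit formula for class-1 ``Whittaker functions'' on $\GL_n$ over $P$-adic fields}, Proc. Japan Acad. 52 (1976).

\bibitem[Wit]{Wit} M.~Witte, \emph{Noncommutative $L$-functions for varieties over finite fields}, in Iwasawa Theory 2012, Springer, 2014.

\bibitem[Yas]{Yas} S.~Yasuda, \emph{The product formula for local constants in torsion rings}, J. Math. Sci. Univ. Tokyo 16 (2009).

\bibitem[Zhu]{Zhu} X.~Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\end{thebibliography}

\end{document}
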